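\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\sh}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cotor}{Cotor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\St}{St}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\title{Vanishing curves for the Adams--Novikov spectral sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

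\begin{document}

\begin{abstract}
We make the nilpotence theorem effective: a map from a $d$-dimensional finite complex to the sphere which is zero in complex bordism has smash nilpotence exponent $d^{O(\log d)}$. We deduce that the $E_\infty$-page of the Adams--Novikov spectral sequence vanishes in stem $n$ above filtration $n\exp(-c\sqrt{\log n})$, for an explicit $c>0$.
\end{abstract}
\maketitle

\section{Introduction}
Let $p$ be a prime, and let $g(n)$ be the largest Adams--Novikov filtration of a nonzero element in the $p$-local stable stems of degree at most $n$. Hopkins and Smith deduced from the nilpotence theorem \cite{DHS} that $g(n)=o(n)$; see \cite{HPS,Mathew} for proofs. This estimate has become a useful tool. It controls error terms in the work of Burklund, Hahn, and Senger on highly connected manifolds \cite{BHS}, and in Burklund's work on the size of the stable stems \cite{Burklund}. It comes with no rate, however. Growth like $\sqrt n$ has been suggested (see the discussions in \cite{Hopkins,Mathew}), but to our knowledge every explicit upper bound proved so far is linear in $n$.

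\begin{rem}
All spectra are $p$-local, $S$ is the sphere, and $H=H\F_p$. Homology and cohomology are reduced, with coefficients in $\F_p$ unless we say otherwise. A spectrum is $k$-connective if its homotopy vanishes in degrees below $k$, and connective if it is $0$-connective.
\end{rem}

The absence of a rate shows up in two other familiar places.
\begin{enumerate}
\item Let $R$ be a connective ring spectrum, and let $\alpha\in\pi_dR$ have zero image in $MU_dR$. Then $\alpha$ is nilpotent by \cite{DHS}, but the theorem does not say which power of $\alpha$ vanishes.
\item Let $\pi_{n,w}$ be the $2$-complete $\C$-motivic stable stems. Andrews and Miller \cite{AM} describe the Adams--Novikov $E_2$-page above a line of slope $1/5$, which gives $g(n)\le n/5+O(1)$ at $p=2$ and determines $\pi_{n,w}$ in the corresponding region. By \cite{HPS}, above a line of any positive slope a fixed power of $\tau$ annihilates $\pi_{n,w}$. For small slopes, neither the line nor the power is explicit.
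\end{enumerate}

We solve the problem of making all of these statements explicit. Parts of our argument resemble the work of Heard and Krause \cite{HK} on the motivic Steenrod algebra $\cA$. They regard a module as a family over the $\tau$-line, test for freeness on the fiber $\tau=0$, where the Hopf algebra $\cA/\tau$ is simple, and carry the resulting vanishing line back along the Bockstein filtration. The resemblance appears twice. The first time, the parameter is a class in a free $\E_2$-algebra. One fiber is cofree over the dual Steenrod algebra, the other is again of the kind we started with, and the Bockstein filtration gives a vanishing region. The second time, we pass to the Adams--Novikov $E_2$-page, which is the fiber of motivic homotopy at $\tau=0$, and, as in \cite{HK}, get a vanishing line from freeness over a finite Hopf algebra of reduced powers. Because we need the constants, we prove the freeness and vanishing statements directly.

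To state the results, for an integer $d\ge1$ put
\[
\kappa(d)=40\,d\,\lceil\log_2 4d\rceil^2 .
\]

\begin{thmx}\label{thm:A}
Let $V$ be a finite spectrum with cells of dimension at most $d$, and let $f\colon V\to S$ be a map whose composite to $MU$ is null. Then $f^{\wedge N}$ is null for $N=\kappa(d)^{\lfloor\log_p(d+1)\rfloor}$.
\end{thmx}

A more precise statement is Theorem~\ref{thm:nil}. Our main result, proved as Theorem~\ref{thm:main}, is the following.

\begin{thmx}\label{thm:B}
For $t\ge1$ let $N_t=\kappa(p^{4t})^t$, so that $\log_pN_t=(4+o(1))t^2$. Let $Y$ be a connective spectrum.
\begin{enumerate}[(i)]
\item The $E_{N_t+1}$-page of the Adams--Novikov spectral sequence for $Y$ is zero in stem $n$ and filtration $s\ge n/p^t+N_t$.
\item Let $0<c<1/2$. If $n$ is large in terms of $p$ and $c$, then every nonzero element of $\pi_nY$ has Adams--Novikov filtration less than
\[
n\cdot p^{-c\sqrt{\log_pn}}.
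\]
\end{enumerate}
\end{thmx}

In particular $g(n)=O(n/(\log n)^k)$ for every $k$. We do not prove the square root bound, or any bound of the form $n^{1-\delta}$; see Remark~\ref{rem:limits}.

We do not assume the nilpotence theorem, but we owe a great deal to its proof. The induction over Ravenel's spectra $X(m)$, the James filtration, the self-maps $b_j$, and the appearance of $H$ when they are inverted all come from \cite{DHS}, which builds on Nishida \cite{Nishida} and Mahowald \cite{Mahowald}. The passage from a finite complex to the sphere is the argument of \cite{HPS}, and our finite complex is a variant of those of Mitchell \cite{Mitchell} and J.~Smith \cite[App.~C]{Orange}. Two things are new. We treat all stages of the James filtration at once, with a single connectivity estimate. We also take the required null-homotopy in $H$ from the map $f$, whose dimension is fixed, rather than from the maps $b_j$, whose dimensions grow during the induction.

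Section~\ref{sec:background} collects the results that we quote. The connectivity estimate is in Section~\ref{sec:modules}, and Theorem~\ref{thm:A} follows in Section~\ref{sec:nil}. In Section~\ref{sec:lines} we prove Theorem~\ref{thm:B} and come back to the two questions above.

\section{Background}\label{sec:background}
For $m\ge1$, let $X(m)$ be the Thom spectrum of the double loop map $\Omega SU(m)\to\Omega SU\simeq BU$. It is an $\E_2$-ring, and $X(1)=S$. Let $D$ be the free $\E_2$-algebra in $\Z$-graded spectra on a sphere $S^{2m-1}$ of weight $1$; we leave $m$ out of the notation. By the Snaith splitting, the underlying augmented $\E_2$-ring of $D$ is $\Sigma^\infty_+\Omega^2S^{2m+1}$. Each weight piece $D(w)$ is a finite spectrum, and is rationally trivial if $w\ge2$. The bar construction $S\otimes_DS=\Sigma^\infty_+\Omega S^{2m+1}$ is the sphere $S^{2mw}$ in each weight $w\ge0$.

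\begin{thm}\label{thm:Xm}
\begin{enumerate}[(i)]
\item The cofiber of $X(m)\to MU$ is $2m$-connective.
\item The group $\pi_{2m-1}X(m)$ is zero unless $m+1$ is a power of $p$.
\item The map $X(m)^*(\CP^m)\to H^*(\CP^m;\Z_{(p)})$ is onto.
\item There is a map of $\E_2$-rings $D\to X(m)$ such that $X(m)\to X(m+1)$ is the base change of the augmentation $D\to S$. In particular $X(m+1)\simeq X(m)\otimes_DS$.
\end{enumerate}
\end{thm}

For (i) and (iii) see \cite{Rav84,DHS}. The group in (ii) is the cokernel of $\pi_{2m}MU\to H_{2m}(MU/X(m);\Z_{(p)})\cong\Z_{(p)}$, so (ii) is Milnor's calculation of the Hurewicz map on indecomposables. Part (iv) comes from taking Thom spectra in the fiber sequence $\Omega^2S^{2m+1}\to\Omega SU(m)\to\Omega SU(m+1)$; see \cite{Beardsley}.

\begin{defn}
Let $M$ be a graded spectrum. A homotopy or homology class of $M(w)$ in dimension $2mw-c$ has \emph{bidegree} $(w,c)$. The \emph{shift} $M\sh{a,b}$ is given by $M\sh{a,b}(w)=\Sigma^{2ma-b}M(w-a)$.
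\end{defn}

Thus $\Sigma^{-1}M=M\sh{0,1}$. The homology $C=H_*D$, with its Steenrod operations, was computed by F.~Cohen \cite[Part~III]{CLM}. We write $\zeta_i$ and $\bar\tau_i$ for the conjugates of Milnor's generators of the classical dual Steenrod algebra $\cA^{\mathrm{cl}}_*$.

\begin{thm}[F.~Cohen]\label{thm:cohen}
There are classes $x_i\in C$ of bidegree $(p^i,1)$ for $i\ge0$, and $y_i\in C$ of bidegree $(p^i,2)$ for $i\ge1$, with the following properties.
\begin{enumerate}[(i)]
\item If $p=2$, then $C=\F_2[x_0,x_1,\ldots]$ and $y_{i+1}=x_i^2$. The coaction is $\psi(x_k)=\sum_{i=0}^k\zeta_i\otimes x_{k-i}^{2^i}$.
\item If $p$ is odd, then $C=\Lambda(x_0,x_1,\ldots)\otimes\F_p[y_1,y_2,\ldots]$. The coaction is
\[
\psi(y_k)=\sum_{i=0}^{k-1}\zeta_i\otimes y_{k-i}^{p^i},\qquad
\psi(x_k)=1\otimes x_k+\sum_{i=0}^{k-1}\bar\tau_i\otimes y_{k-i}^{p^i}.
\]
\end{enumerate}
\end{thm}

For $j\ge0$, let $\fa_j=(x_0,\ldots,x_{j-1},y_1,\ldots,y_j)$. This ideal is a subcomodule of $C$. The class $y_{j+1}$ is primitive and is not a zero divisor in $C/\fa_j$. By a \emph{Hopf module} over a comodule algebra we mean a module in the category of comodules.

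\begin{lem}\label{lem:cofree}
Let $M$ be a graded Hopf module over $C$. Suppose that every element of $M$ is killed by a power of $\fa_j$, and that $y_{j+1}$ acts invertibly on $M$. Then each $M(w)$ is a cofree $\cA^{\mathrm{cl}}_*$-comodule.
\end{lem}
\begin{proof}
By Theorem~\ref{thm:cohen}, there is a map of comodule algebras from $\cA^{\mathrm{cl}}_*$ to the weight zero part of $y_{j+1}^{-1}C/\fa_j$. It is given by $\zeta_k\mapsto x_{j+k}/x_j^{2^k}$ if $p=2$, and by
\[
\zeta_k\mapsto y_{j+1+k}/y_{j+1}^{p^k},\qquad \bar\tau_k\mapsto x_{j+1+k}/y_{j+1}^{p^k}
\]
if $p$ is odd. Filter $M$ by the annihilators of the powers of $\fa_j$. This is an exhaustive increasing filtration by subcomodules, and its quotients are Hopf modules over $y_{j+1}^{-1}C/\fa_j$. In each weight they are therefore Hopf modules over $\cA^{\mathrm{cl}}_*$, and so are cofree. Cofree comodules are injective, so the filtration splits.
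\end{proof}

\begin{lem}\label{lem:GEM}
A bounded below, rationally trivial spectrum $E$ with cofree homology is an $H$-module.
\end{lem}
\begin{proof}
An isomorphism $H_*E\cong\cA^{\mathrm{cl}}_*\otimes W$ is realized by a map from $E$ to the Eilenberg--Mac\,Lane spectrum of the graded vector space $W$. Its cofiber is bounded below, with trivial rational and mod $p$ homology, and so is zero.
\end{proof}

Finally, we need two facts about Steinberg modules. For (i) see \cite[II.10.2]{Jantzen}. For (ii), note that $\St_t$ is an indecomposable tilting module \cite[II.E]{Jantzen} whose highest weight is a $p$-regular partition, and that such modules are the indecomposable summands of tensor powers of $W$ \cite{Mathieu}.

\begin{thm}\label{thm:steinberg}
Let $W$ be an $\F_p$-vector space of dimension $m$, and let $\St_t$ be the simple $GL(W)$-module of highest weight $(p^t-1)(m-1,m-2,\ldots,0)$. Put $k=(p^t-1)\binom m2$.
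\begin{enumerate}[(i)]
\item The module $\St_t$ is projective over the $t$-th Frobenius kernel of $GL(W)$.
\item There is an idempotent $e\in\F_p[\Sigma_k]$ with $eW^{\otimes k}\cong\St_t$.
\end{enumerate}
\end{thm}

\section{Some modules over the free $\E_2$-algebra}\label{sec:modules}
Fix $m\ge1$. In this section a module is a graded left $D$-module, and a cell of bidegree $(a,b)$ is a copy of $D\sh{a,b}$. Since $D$ is an $\E_2$-ring, modules form a monoidal category.

By the description of $S\otimes_DS$, the module $S$ has one cell of bidegree $(i,0)$ for each $i\ge0$, attached in order of weight. Let $J(k)$ be the module formed by the cells with $i\le k$, so that $J(0)=D$. Let $F(k)$ be the fiber of $D\to J(k)$. It has one cell of bidegree $(i,1)$ for each $1\le i\le k$. We abbreviate $J(p^j-1)$ to $J_j$.

\begin{lem}\label{lem:homJ}
The map $D\to J_j$ induces an isomorphism $C/\fa_j\cong H_*J_j$. Consequently $J_j$ is concentrated in weights divisible by $p^j$, and its homotopy is zero in bidegrees $(w,c)$ with $c>2w/p^{j+1}+1$.
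\end{lem}
\begin{proof}
We have $T=H_*(S\otimes_DS)=\F_p[z]$, where $z$ is primitive of bidegree $(1,0)$. The comodule $H_*(S\otimes_DJ(k))$ is the span $T_{\le k}$ of $1,\ldots,z^k$. Descent along $D\to S$ gives a spectral sequence
\[
\Cotor^T(\F_p,T_{\le k})\Longrightarrow H_*J(k),
\]
which converges since the augmentation ideal of $D$ has positive weight. The group $\Cotor^c$ lies in bidegrees $(*,c)$, so there is no room for differentials.

As a coalgebra, $T=T_{\le p^j-1}\otimes\F_p[z^{p^j}]$. Hence $C\to H_*J_j$ is the projection of $\Cotor^T(\F_p,\F_p)$ onto $\Cotor^{\F_p[z^{p^j}]}(\F_p,\F_p)$. The target has the same dimension as $C/\fa_j$ in each bidegree, and it is zero in the bidegrees of the generators of $\fa_j$. This proves the first claim.

Each $J_j(w)$ is a finite spectrum, so the other claims can be checked on homology. Among the generators of $C/\fa_j$, the quantity $c-2w/p^{j+1}$ is positive only for $x_j$ at odd primes. That class is exterior, and its value is less than $1$.
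\end{proof}

The module $J_j$ has no cells outside weights $0,\ldots,p^j-1$. This has the following consequence, which we use three times.
\begin{equation}\label{eq:sparse}
\parbox{0.85\textwidth}{If $M$ is concentrated in weights congruent to $a$ modulo $p^j$, then maps $J_j\sh{a,b}\to M$ correspond bijectively to homotopy classes of $M$ of bidegree $(a,b)$.}
\end{equation}

\begin{lem}\label{lem:selfmap}
There is a map $b_j\colon J_j\sh{p^{j+1},2}\to J_j$ inducing multiplication by $y_{j+1}$. Its cofiber $Q$ lies in a cofiber sequence
\[
J_{j+1}\sh{p^j,1}\to Q\to J_{j+1}.
\]
\end{lem}
\begin{proof}
The homology of $J_j(p^{j+1})$ has basis $y_{j+1},x_{j+1}$. The bottom class $y_{j+1}$ is spherical, and \eqref{eq:sparse} turns it into $b_j$. We have $H_*Q=C/(\fa_j,y_{j+1})$.

The homology of $J_{j+1}(p^{j+1})$ is spanned by $x_{j+1}$, so $J_{j+1}$ has no homotopy in bidegree $(p^{j+1},2)$. By \eqref{eq:sparse}, the map $J_j\to J_{j+1}$ therefore extends over $Q$. The fiber $Q'$ of the extension has homology $x_j\cdot C/\fa_{j+1}$. Thus $Q'$ is concentrated in weights congruent to $p^j$ modulo $p^{j+1}$, and $Q'(p^j)$ is a sphere. Now \eqref{eq:sparse} gives a map $J_{j+1}\sh{p^j,1}\to Q'$. It is a homology isomorphism of finite spectra in each weight, and so is an equivalence.
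\end{proof}

Let $\Gamma_j\to\mathrm{id}\to L_j$ be the finite localization of the category of modules away from the shifts of $J_j$ \cite{Miller}. Both functors preserve colimits and commute with shifts.

\begin{lem}\label{lem:local}
The module $L_{j+1}J_j$ is the telescope $b_j^{-1}J_j$, which is rationally trivial. The module $\Gamma_{j+1}J_j$ is built by colimits and extensions from
\begin{equation}\label{eq:pieces}
J_{j+1}\sh{\epsilon p^j-ip^{j+1},\ \epsilon+1-2i},\qquad i\ge1,\quad\epsilon\in\{0,1\}.
\end{equation}
\end{lem}
\begin{proof}
The fiber of $J_j\to b_j^{-1}J_j$ has an increasing filtration with quotients $\Sigma^{-1}Q\sh{-ip^{j+1},-2i}$ for $i\ge1$. By Lemma~\ref{lem:selfmap}, it is built from the modules \eqref{eq:pieces}. The telescope is rationally trivial because $J_j(w)$ is so for $w>p^j$. It is bounded below in each weight, because the inequality in Lemma~\ref{lem:homJ} is invariant under the shift $\sh{p^{j+1},2}$.

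It remains to show that the spectrum of maps from any shift of $J_{j+1}$ to $b_j^{-1}J_j$ is zero. Since $J_{j+1}$ has finitely many cells, this spectrum is bounded below and rationally trivial. Its homology is computed by a conditionally convergent spectral sequence starting from
\[
\Ext_C(C/\fa_{j+1},\ y_{j+1}^{-1}C/\fa_j).
\]
These groups vanish, as the central element $y_{j+1}$ acts by zero on the first module and invertibly on the second.
\end{proof}

Define modules $G_s$ over $D$ by $G_0=D$ and $G_{s+1}=\Gamma_{s+1}G_s$. The next result is the main estimate of the paper. The point is that the constant $3$ does not depend on $s$ or $m$.

\begin{prop}\label{prop:G}
Let $s\ge0$.
\begin{enumerate}[(i)]
\item The homotopy of $G_s$ is zero in bidegrees $(w,c)$ with $c>2w/p^{s+1}+3$.
\item In each weight, the cofiber of $G_s\to D$ is an iterated extension of $s$ modules over $H$.
\end{enumerate}
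\end{prop}
\begin{proof}
(i) Put $\lambda(a,b)=b-2a/p^{s+1}$. For $j<s$, the value of $\lambda$ on a shift occurring in \eqref{eq:pieces} is at most
\[
2-2i+2ip^{j-s}\le2p^{j-s}.
\]
By Lemma~\ref{lem:local} and induction on $j\le s$, the module $G_j$ is therefore built by colimits and extensions from modules $J_j\sh{a,b}$ with $\lambda(a,b)\le2(p^{-s}+\cdots+p^{j-1-s})$. For $j=s$ this bound is less than $2$. By Lemma~\ref{lem:homJ}, each of these shifts of $J_s$ has the asserted vanishing, and the vanishing is preserved by colimits and extensions.

(ii) It is enough to show that the cofiber $E=L_{j+1}G_j$ of $G_{j+1}\to G_j$ is an $H$-module in each weight. By (i), it is bounded below in each weight. By Lemma~\ref{lem:local}, it is built by colimits and extensions from shifts of $b_j^{-1}J_j$. Hence $E$ is rationally trivial, every element of $H_*E$ is killed by a power of $\fa_j$, and $y_{j+1}$ acts invertibly on $H_*E$. Now apply Lemmas~\ref{lem:cofree} and~\ref{lem:GEM}.
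\end{proof}

\section{The nilpotence exponent}\label{sec:nil}
In this section $V$ is a finite spectrum with cells of dimension at most $d$, where $d\ge1$, and $f\colon V\to S$ is a map. We write $V^r$ and $f^r$ for smash powers. We say that $f$ is \emph{null in} a ring spectrum $R$ if $V\to S\to R$ is null. In that case $f\wedge E$ is null for every $R$-module $E$.

\begin{lem}\label{lem:universal}
Suppose that $f$ is null in $H$. Let $k\ge1$ and $s\ge0$ satisfy $p^{s+1}\ge4k$, and put $N=2sd+7$. Then the map of graded $D$-modules
\[
V^s\wedge F(k)^{\otimes N}\longrightarrow V^s\wedge D\xrightarrow{\ f^s\wedge1\ }D
\]
is null. Here $V$ has weight zero, and the first map is induced by $F(k)\to D$.
\end{lem}
\begin{proof}
By Proposition~\ref{prop:G}(ii), smashing $f^s$ with the weight zero part of the cofiber of $G_s\to D$ gives a null map. So $f^s\colon V^s\to S=D(0)$ lifts to $G_s(0)$. Equivalently, the module map $V^s\wedge D\to D$ lifts to $G_s$.

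The module $V^s\wedge F(k)^{\otimes N}$ has finitely many cells, of bidegrees $(w,c)$ with $w\le Nk$ and $c\ge N-sd$. For these,
\[
c\ge N-sd>N/2+3\ge2w/p^{s+1}+3.
\]
By Proposition~\ref{prop:G}(i), every map from this module to $G_s$ is null.
\end{proof}

\begin{prop}\label{prop:step}
Suppose that $f$ is null in $H$, and that $f^r$ is null in $X(m+1)$ for some $r\ge1$.
\begin{enumerate}[(i)]
\item If $m+1$ is not a power of $p$, then $f^r$ is null in $X(m)$.
\item In any case, $f^{r'}$ is null in $X(m)$ for some $r'\le7rd\log_2(4rd)$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $R=X(m)$.

(i) By Theorem~\ref{thm:Xm}(ii) and the freeness of $D$, the map $D\to R$ factors through the augmentation. So $X(m+1)\simeq R\wedge(S\otimes_DS)$, and $R\to X(m+1)$ has a retraction.

(ii) Forgetting weights and applying $R\otimes_D-$ is a monoidal functor which preserves colimits. By Theorem~\ref{thm:Xm}(iv), the fiber of $R\to X(m+1)$ is the union of the modules $R\otimes_DF(k)$. Its $R$-cells have dimensions $2mi-1$ for $i\ge1$. The map $R\wedge f^r\colon R\wedge V^r\to R$ lifts to this fiber. Since $V^r$ has dimension at most $rd$ and $R$ is connective, it lifts to $R\otimes_DF(k)$ for $k=rd$.

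Let $s\ge0$ be least with $p^{s+1}\ge4k$, and put $N=2sd+7$. Take the $N$-th tensor power of the lift in the category of $R$-modules, and smash with $f^s$. This factors $R\wedge f^{rN+s}$ through the map
\[
V^s\wedge\bigl(R\otimes_DF(k)^{\otimes N}\bigr)\to R,
\]
which is null by Lemma~\ref{lem:universal}. Finally, put $u=\log_2(4rd)$. Then $s\le u$ and $u\ge2$, so $rN+s\le r(2du+7)+u\le7rdu$.
\end{proof}

\begin{thm}\label{thm:nil}
Suppose that $f$ is null in $X(m)$, where $m\le4d$, and let $t=\lfloor\log_pm\rfloor$. Then $f^N$ is null for $N=\kappa(d)^t$.
\end{thm}
\begin{proof}
There is a unital map $X(m)\to H$, so $f$ is null in $H$. Put $\ell=\lceil\log_24d\rceil$ and $\kappa=\kappa(d)=40d\ell^2$. We have $\ell\ge2$, $t\le\ell$, and
\[
\log_2\kappa\le\log_210+\ell+2\log_2\ell\le4\ell.
\]
Thus, for $r\le\kappa^t$,
\[
7d\log_2(4rd)\le7d(\ell+4\ell^2)\le\kappa.
\]
Starting with $r=1$, use Proposition~\ref{prop:step} to descend from $X(m)$ to $X(1)=S$. The exponent changes only at the $t$ powers of $p$ between $2$ and $m$, and each time it is multiplied by at most $\kappa$.
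\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The fiber of $X(d+1)\to MU$ is $(2d+1)$-connective by Theorem~\ref{thm:Xm}(i). So $f$ is null in $X(d+1)$, and Theorem~\ref{thm:nil} applies.
\end{proof}

\section{Free modules, finite complexes, and vanishing lines}\label{sec:lines}
We now prove the main theorem, and then treat the two questions from the introduction. Let $P=H^*BP$ be the Hopf algebra of reduced powers. At $p=2$, its dual is the polynomial part $\F_2[\xi_1,\xi_2,\ldots]$ of the dual of $\cA/\tau$ \cite[Sec.~4]{HK}. Fix $t\ge1$, and let $B\subset P$ be the Hopf subalgebra dual to
\[
B_*=\F_p[\xi_1,\ldots,\xi_t]/(\xi_1^{p^t},\xi_2^{p^{t-1}},\ldots,\xi_t^p),\qquad|\xi_i|=2(p^i-1).
\]
The algebra $P$ is free over $B$, and the two agree in degrees below $q=2(p-1)p^t$. Note that $q-1\ge p^t$.

\begin{prop}\label{prop:Z}
There is a finite spectrum $Z$ with the following properties.
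\begin{enumerate}[(i)]
\item It has a single cell of dimension $0$, and its other cells have even dimensions between $2$ and $p^{4t}$.
\item Its cohomology is a free $B$-module.
\item The unit $S\to X(p^t)$ extends over the bottom cell $S\to Z$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $m=p^t$, and let $W=H^*\CP^m$, with basis $x,\ldots,x^m$. The action of $B$ makes $W$ a representation of the finite group scheme $\Spec B_*$. The coaction sends $x$ to $\sum_{i=0}^tx^{p^i}\otimes\xi_i$, so the representation is faithful. All $p^t$-th powers vanish in the augmentation ideal of $B_*$. Hence $\Spec B_*$ is a closed subgroup of the $t$-th Frobenius kernel of $GL(W)$. By Theorem~\ref{thm:steinberg}(i), $\St_t$ is projective over $B$, and so is free.

Take $k$ and $e$ as in Theorem~\ref{thm:steinberg}(ii). The idempotent $e$ lifts to $\Z_{(p)}[\Sigma_k]$, since $\mathbb{Q}$ is a splitting field for $\Sigma_k$ \cite[\S30]{CR}. We obtain a summand of $(\CP^m)^{\wedge k}$ with cohomology $\St_t$. Its cells have even dimensions between $0$ and $2mk\le m^4$. The grading of $W$ is given by a regular cocharacter of $GL(W)$, so the lowest degree of $\St_t$ is an extremal weight space, and has dimension one. Let $Z$ be this summand, desuspended so that its bottom cell has dimension $0$. Then (i) and (ii) hold.

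By Theorem~\ref{thm:Xm}(iii), every $\Z_{(p)}$-cohomology class of $(\CP^m)^{\wedge k}$ lifts to $X(m)$-cohomology. This property passes to summands. Applying it to the generator of $H^0(Z;\Z_{(p)})$ gives (iii).
\end{proof}

Let $I$ be the fiber of $S\to MU$, and write $\iota\colon I^{a+1}\to I^a$ for the maps in the tower of its smash powers. The Adams--Novikov spectral sequence of $Y$ is that of the tower $I^a\wedge Y$. An element of $\pi_nY$ has filtration at least $a$ if it lifts to $I^a\wedge Y$.

The next lemma is a topological form of the principle that freeness gives a vanishing line; compare \cite{AD,MW,HK} and \cite{HPS}.

\begin{lem}\label{lem:line}
For $a\ge1$, the map $\iota\colon I^a\wedge Z\to I^{a-1}\wedge Z$ factors through an $a(q-1)$-connective spectrum.
\end{lem}
\begin{proof}
Let $U$ be a $c$-connective spectrum of finite type, with cells all of the same parity, such that $H^*U$ is free over $B$. Choose a homogeneous $B$-basis and lift it to $BP$-cohomology, which is possible by parity. We get a map $U\to K$ to a sum of suspensions of $BP$. On cohomology it is surjective, and bijective in degrees below $c+q$. The kernel is $B$-free, because the surjection splits over $B$. So the fiber of $U\to K$ satisfies the same hypotheses as $U$, and is $(c+q-1)$-connective. The map from this fiber to $U$ is null after smashing with $MU$, again by parity.

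Iterating gives an $MU$-Adams resolution $Z=Z_0\leftarrow Z_1\leftarrow\cdots$ in which $Z_a$ is $a(q-1)$-connective. Any two Adams resolutions map to each other. Thus there are self-maps $\theta_a$ of $I^a\wedge Z$ which factor through $Z_a$, commute with $\iota$, and have $\theta_0=1$.

Put $\delta_a=1-\theta_a$. We claim that $\delta_a\iota=0$ for all $a$; this is clear for $a=0$. If $\delta_{a-1}\iota=0$, then $\iota\delta_a=0$, so $\delta_a$ factors through the $MU$-module $\Sigma^{-1}MU\wedge I^{a-1}\wedge Z$. As $MU\wedge\iota$ is null, $\delta_a\iota=0$. This proves the claim. It follows that $\iota\delta_a=0$ for $a\ge1$, that is, $\iota=\iota\theta_a$.
\end{proof}

\begin{thm}\label{thm:main}
Let $t\ge1$ and $N=N_t$, and let $Y$ be a connective spectrum. Then the map
\begin{equation}\label{eq:main}
\pi_n(I^{a+N}\wedge Y)\to\pi_n(I^a\wedge Y)
\end{equation}
is zero whenever $a\ge0$ and $a\ge n/p^t$. Consequently both parts of Theorem~\ref{thm:B} hold.
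\end{thm}
\begin{proof}
Let $f\colon V\to S$ be the fiber of the bottom cell of $Z$. By Proposition~\ref{prop:Z}, $V$ is connective of dimension at most $p^{4t}$, and $f$ is null in $X(p^t)$. By Theorem~\ref{thm:nil}, $f^N$ is null. So $Y$ is a retract of the cofiber of $f^N\wedge Y$. This cofiber has a filtration with $N$ quotients $Z\wedge V^i\wedge Y$, for $0\le i<N$.

If $b\ge a$, then $n<(b+1)(q-1)$. Since $V^i\wedge Y$ is connective, Lemma~\ref{lem:line} shows that $\iota\colon I^{b+1}\to I^b$ induces zero on $\pi_n$ after smashing with any one of these quotients. Each application of $\iota$ therefore moves a class in $\pi_n$ one step through the filtration, and $N$ applications kill it. This proves that \eqref{eq:main} is zero.

For Theorem~\ref{thm:B}(i), let $n\ge0$ and $s\ge n/p^t+N$. Consider a class in stem $n$ and filtration $s$ which survives to $E_{N+1}$. Its boundary in $\pi_{n-1}(I^{s+1}\wedge Y)$ lifts to $I^{s+1+N}\wedge Y$, and so is zero. The class therefore comes from an element of $\pi_n(I^s\wedge Y)$. That element maps to zero in $\pi_n(I^{s-N}\wedge Y)$, which means that the class is zero in $E_{N+1}$. In negative stems the $E_1$-page already vanishes.

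For Theorem~\ref{thm:B}(ii), take $a=\lceil n/p^t\rceil$ in \eqref{eq:main}. We see that a nonzero element of $\pi_nY$ has filtration less than $n/p^t+N_t$, for every $t\ge1$. Choose $c<c'<1/2$, and put $t=\lfloor c'\sqrt{\log_pn}\rfloor$. Then $N_t\le n^{4c'^2+o(1)}$ with $4c'^2<1$, and $n/p^t\le n\cdot p^{1-c'\sqrt{\log_pn}}$. For large $n$, the sum is less than $n\cdot p^{-c\sqrt{\log_pn}}$.
\end{proof}

\begin{rem}\label{rem:limits}
The exponent in Theorem~\ref{thm:nil} is not polynomial in $d$ because we lose a factor of roughly $d$ at each power of $p$. If Theorem~\ref{thm:A} held with an exponent $d^{O(1)}$, the proof above would give $g(n)=O(n^{1-\delta})$ for some $\delta>0$. We do not know whether such an exponent exists, and the square root bound for $g$ remains open.
\end{rem}

\begin{exmp}
Let $R$ be a connective ring spectrum, and let $\alpha\in\pi_dR$, with $d\ge1$, have zero image in $MU_dR$. Then $\alpha$ lifts to $I\wedge R$. Since $R$ is connective, it lifts to $V\wedge R$, where $V$ is a finite $d$-skeleton of $I$. Applying Theorem~\ref{thm:A} to $V\to S$ gives
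\[
\alpha^N=0\qquad\text{for}\qquad N=\kappa(d)^{\lfloor\log_p(d+1)\rfloor}.
\]
This exponent does not depend on $R$ or on the order of $\alpha$.
\end{exmp}

\begin{exmp}
Let $p=2$. By \cite{GIKR}, the motivic stem $\pi_{n,w}$ is the $2$-completion of $\pi_n\operatorname{Tot}(\tau_{\ge2w}MU^{\wedge\bullet+1})$, and multiplication by $\tau$ is induced by the maps between these connective covers. Comparing the Tot towers identifies this group with the $2$-completion of the image of $\pi_nI^s\to\pi_nI^{s-1}$, where $s=2w-n$ and $I^s=S$ for $s\le0$. Multiplication by $\tau$ becomes $\iota^2$. Theorem~\ref{thm:main} now shows that, for $t\ge1$ and $n\ge0$,
\[
\tau^{N_t}\cdot\pi_{n,w}=0\qquad\text{whenever}\qquad2w-n\ge n/2^t+N_t.
\]
So both the line and the power of $\tau$ are explicit, for slopes as small as we like.
\end{exmp}

\end{document}
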